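\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{exmp}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The one-dimensional Vlasov--Riesz system]{Global regularity for the one-dimensional Vlasov--Riesz system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov equation on the line or the circle when the force between two particles is a multiple of $\sgn(x)|x|^{-\gamma}$. For $0<\gamma\le1$, where the force is more singular than the Coulomb force, we show that all compactly supported $C^{1,\alpha}$ data give global classical solutions, whatever their size and whatever the sign of the interaction. The endpoint $\gamma=1$, the logarithmic potential, is critical for the scaling. There the gradient of a solution grows at most doubly exponentially. It follows that plane-symmetric solutions of the flat Vlasov--Poisson system and of the pure Vlasov--Manev system on a torus never blow up.

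The proof adapts the global existence argument for geodesics on the quantomorphism group, in which a transported scalar controls the gradient of the velocity up to a logarithm. For the Vlasov equation that estimate misses by a full derivative at each fixed time. We show that it holds after integration along any one trajectory.
\end{abstract}

\maketitle

\section{Introduction and Background}

The Vlasov equation describes a collisionless gas whose particles move in the field that they generate together. For the Coulomb interaction, smooth solutions persist for all time in dimensions one \cite{Io}, two \cite{UO} and three \cite{Pf,LP}. Our aim is to reach the same conclusion for more singular interactions. In dimension $d$ the \emph{Vlasov--Riesz system} is
\begin{equation}\label{riesz}
\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=\pm\nabla(-\Delta)^{-\beta/2}\int F\,dv,
\end{equation}
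and $\beta=2$ is the Coulomb case. For $d=1$ and $\beta=2-\gamma$ we write it as
\begin{equation}\label{vlasov}
\begin{gathered}
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\qquad E=K*\rho,\\
\rho=\int f\,dv,\qquad K(x)=\kappa\,\sgn(x)\,|x|^{-\gamma},
\end{gathered}
\end{equation}
where $\kappa$ is a real constant. The position $x$ lies in $M=\R$ or $M=\R/\Z$. Functions on the circle are regarded as periodic functions on $\R$. The convolution is a principal value at the origin and, in the periodic case, at infinity. Throughout, $0<\gamma\le1$.

The case $\beta=1$ of \eqref{riesz} was studied in three dimensions, as the pure Manev system, by Bobylev, Dukes, Illner and Victory. They proved local existence \cite{IVDB} and found attractive solutions that blow up \cite{BDIV}. Choi and Jeong \cite{CJ} extended both results to other exponents, and Chaub \cite{Ch} gave a local theory for more singular forces. Global solutions are known for small data; see for example \cite{HK}. For large data, global regularity with $\beta<2$ has to our knowledge been open in every dimension and for both signs. Our contribution is to settle it in dimension one for the whole range $1\le\beta<2$. The precise statement is Theorem \ref{global}.

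The method comes from the work of Ebin and Preston \cite{EP} on the quantomorphism group, which builds on Wolibner \cite{Wo} and Kato \cite{Ka}. There the geodesic equation reduces to $\partial_tm+\{h,m\}=0$ on a symplectic manifold. The scalar $m$ is transported, so its supremum is conserved. Since $h$ is two derivatives smoother than $m$, a splitting into near and far particles bounds the second derivatives of $h$ up to a logarithm, and a logarithmic loss cannot cause blowup. Equation \eqref{vlasov} is a Lie--Poisson equation for the same Poisson algebra \cite{MW}, with $m=f$ and $h=v^2/2+\Phi$, where $E=-\partial_x\Phi$. But now $\Phi$ gains only $2-\gamma$ derivatives. When $\gamma=1$, the field $E$ is a multiple of the Hilbert transform of $\rho$, and a bound on $f$ does not even bound $E$.

We recover the missing derivative from the motion of the particles. The linearized flow along a trajectory $X(t)$ is $z''=qz$ with $q(t)=\partial_xE(t,X(t))$. To control it one needs only an $L^2$ bound on a \emph{primitive} of $q$. We label the other particles by the time $t_0$ and the relative velocity $\nu$ at which they cross $X$. For $\gamma=1$ the primitive then becomes an integral over $d\nu/|\nu|$ of Hilbert transforms in $t_0$ of bounded functions, and the integral in $\nu$ produces a single logarithm. The bending of the trajectories threatens to produce a second one, which would be fatal. A Wronskian identity shows that it does not.

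Several of the ingredients have a history. Integrating the field along a trajectory is the basis of the proofs of Pfaffelmoser \cite{Pf} and Schaeffer \cite{Sc}. That such integration gains derivatives was used by Champagnat and Jabin \cite{CJa} and by Han-Kwan and Rousset \cite{HR}. The substitution in Lemma \ref{jacobi} is the quasi-derivative of Sturm--Liouville theory \cite{SS}, and \eqref{loginequality} is an inequality of Beale--Kato--Majda type \cite{BKM}.

\begin{exmp}\label{flat}
If matter is confined to a plane but interacts through the three-dimensional potential $1/|x|$, we get \eqref{riesz} with $d=2$ and $\beta=1$. This is the \emph{flat Vlasov--Poisson system}, a model of thin galaxies \cite{Re}. Classical solutions are known to exist locally and weak solutions globally \cite{Di}. Solutions invariant under translation in one direction reduce to \eqref{vlasov} with $\gamma=1$. The same equation, with $f$ of variable sign, describes a thin layer of vorticity in an unbounded Couette flow \cite{BDY}.
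\end{exmp}

\begin{exmp}\label{scaling}
If $f$ solves \eqref{vlasov} on the line, so does $f(\lambda^{\gamma-1}t,\lambda x,\lambda^{2-\gamma}v)$, and the two have the same supremum. Small structures therefore evolve slowly when $\gamma<1$ and quickly when $\gamma>1$. At $\gamma=1$ we have the scaling of vorticity in a planar ideal fluid. Thus our range ends where the conserved supremum stops controlling small scales.
\end{exmp}

We begin with some elementary facts. Fix $0<\alpha\le1/3$, and write $[\,\cdot\,]_\alpha$ for the H\"older seminorm. The notation $a\lesssim b$ means $a\le Cb$, where $C$ may depend on $\gamma$, $\kappa$, $\alpha$ and the initial datum, but never on time.

Let $\psi$ be a smooth even function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $r=1,\frac12,\frac14,\dots$ put
$$K_r(x)=K(x)\big(\psi(x/r)-\psi(2x/r)\big),\qquad K^r(x)=K(x)\big(1-\psi(x/r)\big).$$
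Then $K=K^1+\sum_rK_r$, and the kernels $K^r$ are the partial sums. All of these kernels are odd, and
\begin{equation}\label{kernel}
\|\partial^jK_r\|_{L^1}\lesssim r^{1-\gamma-j},\qquad |\partial^jK^r(x)|\lesssim|x|^{-\gamma-j}.
\end{equation}

\begin{proposition}\label{potential}
Let $\varrho\in C^{1,\alpha}(\R)$ be periodic or compactly supported, and let $\mu=\sup_x\int_x^{x+1}|\varrho|$. Then $(K^r)'*\varrho$ converges uniformly to $(K*\varrho)'$ as $r\to0$, and
\begin{align}
\|(K*\varrho)'\|_{C^\alpha}&\lesssim\mu+\|\varrho'\|_{C^\alpha},\label{schauder}\\
\|(K*\varrho)'\|_\infty&\lesssim1+\mu+\ell\,\|\varrho'\|_\infty,\label{loginequality}
\end{align}
where $\ell=\log(2+[\varrho']_\alpha)$ if $\gamma=1$ and $\ell=1$ if $\gamma<1$.
\end{proposition}

\begin{proof}
Each derivative of $K^1*\varrho$ of positive order is $O(\mu)$. Since $K_r$ has mean zero,
\begin{align*}
\|K_r*\varrho'\|_\infty&\lesssim\min\big(r^{1-\gamma}\|\varrho'\|_\infty,\ r^\alpha[\varrho']_\alpha\big),\\
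\|K_r'*\varrho'\|_\infty&\lesssim r^{\alpha-1}[\varrho']_\alpha.
\end{align*}
Now sum over $r$. For \eqref{schauder}, split the sum where $r$ equals the distance between the two points being compared. For \eqref{loginequality} with $\gamma=1$, split it at $r^\alpha=(2+[\varrho']_\alpha)^{-1}$.
\end{proof}

By a \emph{solution} on $[0,T]$ we mean a real, compactly supported function $f\in C^1([0,T]\times M\times\R)$ which satisfies \eqref{vlasov} and for which $f(t)$ is bounded in $C^{1,\alpha}$. By Proposition \ref{potential}, $\partial_xE$ is bounded and continuous, so the system
$$X'=W,\qquad W'=E(t,X)$$
has a $C^1$ flow $\eta_t$ on $\R^2$. We write $\eta_t(c)=(X_c(t),W_c(t))$ and $\eta_{t,s}=\eta_t\circ\eta_s^{-1}$. A \emph{trajectory} is any solution of this system, whether or not it lies in the support of $f$. The flow preserves area, and
\begin{equation}\label{transport}
f(t)=f_0\circ\eta_t^{-1}.
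\end{equation}
Hence $\|f(t)\|_\infty$ and $\|f(t)\|_{L^1(M\times\R)}$ are constant. The derivative of the flow along the trajectory $X_c$ is governed by
\begin{equation}\label{jacobieq}
z''=q_cz,\qquad q_c(t)=\partial_xE(t,X_c(t)),
\end{equation}
whose solutions we call \emph{Jacobi fields}.

\section{H\"older estimates for the flow}

In this section we show that the Lipschitz norm of the flow bounds its $C^{1,\alpha}$ norm by a polynomial. Only the logarithm of that bound will matter later, so we make no attempt to keep the exponents small.

Here and in the next section, $f$ is a fixed solution on $[0,T]$. Let
\begin{gather*}
V(t)=e+\sup\{|v|:(x,v)\in\supp f(s),\ 0\le s\le t\},\\
N(T)=T+V(T)+\sup_{t\le T}\|D\eta_t\|_\infty,\qquad L(T)=\log N(T).
\end{gather*}
Without an argument, $V$, $N$ and $L$ denote the values at $T$. A matrix in $SL_2(\R)$ has the same norm as its inverse, so \eqref{transport} gives
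$$\|\nabla f(t)\|_\infty\lesssim N,\qquad\|\rho(t)\|_\infty\lesssim V(t),\qquad\|\partial_x\rho(t)\|_\infty\lesssim N^2.$$

Put $E_r=K_r*\rho$ and $E^1=K^1*\rho$. The function $E^1$ and each of its $x$-derivatives are $O(\|\rho\|_{L^1(M)})=O(1)$. For $E^1$ itself in the periodic case, write $\rho$ as its mean plus the derivative of a periodic function, and integrate by parts.

\begin{lemma}\label{field}
For $t\le T$ we have $\|\partial_x^jE_r\|_\infty\lesssim N^2r^{1-j}$ for $j=0,1,2$, and
\begin{equation}\label{modulus}
|E(t,x+y)-E(t,x)|\lesssim N^2r\log(2/r)\qquad\text{if }|y|\le2r\le2.
\end{equation}
Moreover $\|E(t)\|_\infty\lesssim V(t)L$ if $\gamma=1$, and $\|E(t)\|_\infty\lesssim V(t)^\gamma$ if $\gamma<1$.
\end{lemma}

\begin{proof}
The first estimate follows from \eqref{kernel} and the bound on $\partial_x\rho$, using the oddness of $K_r$ when $j=0$. Summing the cases $j=0$ and $j=1$ over the scales below and above $r$, respectively, gives \eqref{modulus}. For the last assertion, sum $\|E_r\|_\infty\lesssim\min(V(t),N^2r)$ when $\gamma=1$, and $\|E_r\|_\infty\lesssim\min(r^{1-\gamma}V(t),r^{-\gamma})$ when $\gamma<1$.
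\end{proof}

The bound on $\partial_xE_r$ is not summable in $r$. It becomes so after integration along a trajectory.

\begin{lemma}\label{smallscales}
For every trajectory $(X,W)$ and every $t\le T$,
$$\Big|\int_0^t\partial_xE_r(s,X(s))\,ds\Big|\lesssim N^5r^{1/2}.$$
\end{lemma}

\begin{proof}
Let $g(t,y,w)=f(t,X(t)+y,W(t)+w)$. Then
$$\partial_tg+w\,\partial_yg+D\,\partial_wg=0,\qquad D=E(t,X+y)-E(t,X),$$
and $\partial_xE_r(t,X)=\iint K_r(-y)\,\partial_yg\,dy\,dw$. Where $|w|>r$ we use the equation to eliminate $\partial_yg$. This gives
\begin{align*}
\partial_xE_r(t,X)={}&-\frac{d}{dt}\iint_{|w|>r}K_r(-y)\,\frac gw\,dy\,dw\\
&-\iint_{|w|>r}K_r(-y)\,\frac{D\,\partial_wg}{w}\,dy\,dw\\
&+\iint_{|w|\le r}K_r(-y)\,\partial_yg\,dy\,dw.
\end{align*}
At each time, $g$ vanishes for $w$ outside an interval of length $2V$. The integral of $1/|w|$ over the part of that interval where $|w|>r$ is $O(L\log(2/r))$.

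Since $K_r$ is odd, $|\int K_r(-y)g\,dy|\lesssim Nr$, so the first double integral is $O(NLr\log(2/r))$. By \eqref{modulus} the second is $O(N^3Lr\log^2(2/r))$. The third is $O(Nr)$. Now integrate in time and use $T\le N$.
\end{proof}

\begin{theorem}\label{polynomial}
There is a number $P\ge N$ with $\log P\lesssim L$ such that
$$\|D\eta_{t,s}\|_{C^\alpha}+\|f(t)\|_{C^{1,\alpha}}+\|\partial_xE(t)\|_{C^\alpha}\le P$$
for all $s,t\in[0,T]$.
\end{theorem}

\begin{proof}
Let $a,c\in\R^2$ with $0<|a-c|\le1$, so that $|X_a-X_c|\le N|a-c|$. By Lemmas \ref{field} and \ref{smallscales},
\begin{align*}
\Big|\int_0^t(q_c-q_a)\,ds\Big|&\lesssim N^2|a-c|+\sum_r\min\big(N^4|a-c|/r,\ N^5r^{1/2}\big)\\
&\lesssim N^5|a-c|^{1/3}.
\end{align*}

Write $J_a(t)=D\eta_t(a)$. By \eqref{jacobieq},
$$(J_a^{-1}J_c)'=(q_c-q_a)\,J_a^{-1}\begin{pmatrix}0&0\\1&0\end{pmatrix}J_c.$$
Since $\det J_a=1$, each entry of the matrix multiplying $q_c-q_a$ is, up to sign, an entry of the first row of $J_a$ times an entry of the first row of $J_c$. The time derivative of the first row is the second row. Hence this matrix and its time derivative are $O(N^2)$. Integrating by parts in time, we find that $J_a^{-1}J_c$ differs from the identity by $O(N^8|a-c|^{1/3})$.

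Thus $\|D\eta_t\|_{C^{1/3}}\lesssim N^9$. Polynomial bounds for $D\eta_t^{-1}$ and $D\eta_{t,s}$ follow from the chain rule. Those for $f$ and $\partial_xE$ then follow from \eqref{transport} and \eqref{schauder}. We take $P=CN^C$ with $C$ large.
\end{proof}

\section{Jacobi fields and crossing trajectories}

We turn now to the logarithmic estimate. We first show that an $L^p$ bound on a primitive of $q_c$ makes the trajectories nearly straight on short time intervals. We then show that nearly straight trajectories give such a bound. An induction on the length of the interval closes the argument.

If $\gamma=1$, set $p=2$ and $A=L$. If $\gamma<1$, fix a finite $p\ge2$ with $1/p<1-\gamma$, and set $A=V^{1-\gamma}$. In both cases $A\ge1$.

\begin{defn}
For an interval $I\subset[0,T]$, let $\|b\|_I=(|I|^{-1}\int_I|b|^p\,dt)^{1/p}$. Let $b_{c,I}$ be the primitive of $q_c$ with mean zero on $I$, and put
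$$B(I)=\sup_{c\in\R^2}\|b_{c,I}\|_I.$$
\end{defn}

Note that $\|b_{c,I}\|_I\le2\|b\|_I$ for any primitive $b$ of $q_c$.

\begin{lemma}\label{jacobi}
There is an absolute constant $c_0\in(0,1)$ with the following properties. Suppose $b\in C^1(I)$, $\|b\|_I\le B$, $|I|\le\tau$ and $\tau B\le c_0$.
\begin{enumerate}
\item[(a)] If $z''=b'z$ and $u=z'-bz$, then the values of $|z|+\tau|u|$ at any two points of $I$ are comparable, with an absolute constant.
\item[(b)] Let $t_0\in I$ and $s=t-t_0$. Let $x$ and $y$ be the solutions with
$$x(t_0)=0,\quad x'(t_0)=1,\quad y(t_0)=1,\quad y'(t_0)=b(t_0),$$
and put $m(t)=\big|\int_{t_0}^t|b|\big|+|s|\tau B^2$. Then
$$|x/s-1|+|y-1|\lesssim m(t),\qquad\tfrac12\le x/s\le\tfrac32.$$
\item[(c)] We have $m(t)\le2B\tau^{1/p}|s|^{1-1/p}$ and $\int_Im^2s^{-2}\,dt\lesssim B$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equation is equivalent to the system
\begin{equation}\label{quasi}
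z'=u+bz,\qquad u'=-bu-b^2z.
\end{equation}
In the variables $(z,\tau u)$ the coefficients are $\pm b$, $1/\tau$ and $-\tau b^2$. Their integrals over $I$ are at most $1$ in absolute value, so (a) follows from Gronwall's inequality.

For the solution $x$, part (a) gives $|u|\lesssim1$, and the first equation of \eqref{quasi} then gives $|x|\lesssim|s|$. The second equation gives $|u-1|\lesssim m$, and the first now gives $|x-s|\lesssim|s|m$. For the solution $y$ we have $u(t_0)=0$ and $|y|\lesssim1$. Hence $|u|\lesssim\int_Ib^2\le\tau B^2$, and so $|y-1|\lesssim m$. Since $m\le2c_0$ and all these constants are absolute, we obtain (b) when $c_0$ is small.

The first estimate in (c) is H\"older's inequality. By Hardy's inequality, $\int_Im^2s^{-2}\,dt\lesssim\tau B^2+\tau^3B^4\lesssim B$.
\end{proof}

In the next three results, $I=[t_-,t_+]\subset[0,T]$ is an interval of length $\tau\le1$ such that
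\begin{equation}\label{hypothesis}
\tau B\le c_0,\qquad B=B(I).
\end{equation}
Lemma \ref{jacobi} then applies along every trajectory. In particular, if $X_{t,t_0}$ denotes the first component of $\eta_{t,t_0}$, then
\begin{equation}\label{twist}
\frac12\le\frac{\partial_vX_{t,t_0}}{t-t_0}\le\frac32\qquad\text{on }\R^2,\text{ for distinct }t,t_0\in I.
\end{equation}
We also fix a trajectory $(X,W)$ and write
$$\xi_c(t)=X(t)-X_c(t),\qquad\sigma(c)=(\sigma_-,\sigma_+)=\big(\xi_c(t_-),\xi_c(t_+)\big).$$

\begin{lemma}\label{coordinates}
The map $\sigma$ is a $C^1$ diffeomorphism of $\R^2$ satisfying $\tau/2\le|\det D\sigma|\le3\tau/2$.
\begin{enumerate}
\item[(a)] If $\sigma_-\sigma_+\ge0$, then for $t\in I$,
$$|\xi_c(t)|\ge\frac{(t_+-t)|\sigma_-|+(t-t_-)|\sigma_+|}{3\tau}.$$
\item[(b)] The map
\begin{equation}\label{crossingmap}
(t_0,\nu)\mapsto c=\eta_{t_0}^{-1}\big(X(t_0),W(t_0)-\nu\big)
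\end{equation}
is a bijection from $(t_-,t_+)\times(\R\setminus\{0\})$ onto $\{\sigma_-\sigma_+<0\}$. Its Jacobian determinant has absolute value $|\nu|$, and $|\sigma(c)|\le\frac32\tau|\nu|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{twist} with $t_0=t_-$ and $t=t_+$, because $\eta_{t_-}$ preserves area.

Regard $\xi_c(t)$ as a function of $\sigma$. Its derivative with respect to $\sigma_+$ is a Jacobi field which is $0$ at $t_-$ and $1$ at $t_+$. By Lemma \ref{jacobi}(b) it is at least $(t-t_-)/(3\tau)$. In the same way, the derivative with respect to $\sigma_-$ is at least $(t_+-t)/(3\tau)$. Integrating along the segment from $0$ to $\sigma$ gives (a).

If $c$ is given by \eqref{crossingmap}, then
\begin{equation}\label{average}
\xi_c(t)=\nu\int_0^1x_\theta(t)\,d\theta,
\end{equation}
where $x_\theta$ is the Jacobi field with $x_\theta(t_0)=0$ and $x_\theta'(t_0)=1$ along the trajectory through $(X(t_0),W(t_0)-\theta\nu)$ at time $t_0$. Hence $\xi_c(t)/(\nu(t-t_0))$ lies in $[\frac12,\frac32]$. This shows that $t_0$ is the only zero of $\xi_c$ in $I$, that $\sigma_-\sigma_+<0$, and that $|\sigma|\le\frac32\tau|\nu|$. Conversely, if $\sigma_-\sigma_+<0$, then $\xi_c$ has an interior zero $t_0$, and $\nu=\xi_c'(t_0)\neq0$ because $\xi_c\not\equiv0$. Finally, $D\eta_{t_0}$ takes the two partial derivatives of \eqref{crossingmap} to $(\nu,0)$ and $(0,-1)$.
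\end{proof}

The next lemma compares the effect of a crossing particle with that of a particle moving in a straight line. When $\gamma=1$, a direct estimate of the difference would lose a logarithm.

\begin{lemma}\label{wronskian}
Let $c$ be given by \eqref{crossingmap}, and let $s=t-t_0$. The function $K'(\xi_c(t)/\nu)-K'(s)$ is bounded on $I$, and its primitive $R(t;t_0,\nu)$ with mean zero on $I$ satisfies
$$|R(t;t_0,\nu)|\lesssim B\,(\tau/|s|)^{1/2}.$$
\end{lemma}

\begin{proof}
Put $\bar x=\xi_c/\nu$. Since $|\xi_c''|\le P|\xi_c|$, we have
\begin{equation}\label{cubic}
|\bar x-s|\lesssim P|s|^3,
\end{equation}
which proves boundedness. It suffices to find some primitive satisfying the estimate, since its mean is then $O(B)$. Let $x_\theta$ be as in \eqref{average}. Let $b_\theta$ be the primitive with mean zero that belongs to the same trajectory, and let $y_\theta$ and $m_\theta$ be the corresponding functions from Lemma \ref{jacobi}. Write $x_\theta=s(1+e_\theta)$, so that $|e_\theta|\lesssim m_\theta$ and $|e_\theta|\le\frac12$.

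If $\gamma<1$, Lemma \ref{jacobi}(c) gives $|K'(\bar x)-K'(s)|\lesssim B\tau^{1/p}|s|^{-\gamma-1/p}$. By the choice of $p$, the integral of this over $I$ is $O(B\tau^{1-\gamma})$, and we are done.

Now let $\gamma=1$, so that $K'(x)=-\kappa x^{-2}$. We expand $\bar x^{-2}$ and $x_\theta^{-2}$ using $(1+e)^{-2}=1-2e+O(e^2)$. The linear terms agree after integration in $\theta$, and so
$$\Big|\bar x^{-2}-\int_0^1x_\theta^{-2}\,d\theta\Big|\lesssim s^{-2}\int_0^1m_\theta^2\,d\theta.$$
By Lemma \ref{jacobi}(c), the right side has integral $O(B)$ over $I$.

It remains to treat $x_\theta^{-2}-s^{-2}$. The Wronskian $x_\theta'y_\theta-x_\theta y_\theta'$ is identically $1$, so
$$\frac1{x_\theta^2}-\frac1{s^2}=\frac{d}{dt}\Big(\frac1s-\frac{y_\theta}{x_\theta}\Big)\qquad\text{for }t\ne t_0.$$
Near $t_0$ we have $x_\theta=s+O(s^3)$ and $y_\theta=1+b_\theta(t_0)s+O(s^2)$. Thus the function in parentheses tends to $-b_\theta(t_0)$ from both sides, and it is a primitive on all of $I$. By Lemma \ref{jacobi}(b) and (c), it is bounded by a constant times $m_\theta/|s|\lesssim B(\tau/|s|)^{1/2}$. Integrating in $\theta$ completes the proof.
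\end{proof}

\begin{proposition}\label{improvement}
There is a constant $C_1\ge1$, independent of $I$ and $T$, such that if $1/P\le\tau\le1$ and \eqref{hypothesis} holds, then $B(I)\le C_1A$.
\end{proposition}

\begin{proof}
Let $q(t)=\partial_xE(t,X(t))$, and let $b$ be its primitive with mean zero on $I$. Since the trajectory is arbitrary, it suffices to find a primitive of $q$ whose norm is $O(A)$.

Choose a smooth function $\chi\colon\R^2\to[0,1]$ equal to $1$ on the unit disc and supported in the disc of radius $2$. Put $\delta=P^{-2-1/\alpha}$, and split the datum as
$$f_0^{\inn}(c)=f_0(c)\,\chi\big(\sigma(c)/\delta\big),\qquad f_0^{\out}=f_0-f_0^{\inn}.$$
We transport both parts by $\eta_t$. Their densities give a splitting $q=q^{\inn}+q^{\out}$. We treat the inner part first, and then divide the outer part according to whether a particle crosses $X$.

\smallskip
\emph{Nearby particles.} Fix $t\in I$ and put $\sigma_t=\sigma\circ\eta_t^{-1}$. By Theorem \ref{polynomial}, $\|D\sigma_t\|_{C^\alpha}\lesssim P$. By Lemma \ref{coordinates}, the inverse of $\sigma_t$ has Lipschitz constant $O(P/\tau)=O(P^2)$. Hence $f^{\inn}(t)$ is supported within distance $O(P^2\delta)$ of $(X(t),W(t))$.

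At that point the components of $-\partial_x\sigma_t$ are the values at $t_\pm$ of the Jacobi field with $z(t)=1$ and $z'(t)=0$. By Lemma \ref{jacobi}(a) they are $O(1+\tau|b(t)|)$. Since $P(P^2\delta)^\alpha=1$, the same bound on $\partial_x\sigma_t$ holds throughout the support of $f^{\inn}(t)$.

One of the times $t_\pm$ is at distance at least $\tau/2$ from $t$. By \eqref{twist}, each vertical line therefore meets the support of $f^{\inn}(t)$ in a set of length $O(\delta/\tau)$. It follows that
$$\|\partial_x\rho^{\inn}(t)\|_\infty\lesssim\frac\delta\tau\Big(P+\frac{1+\tau|b(t)|}{\delta}\Big)\lesssim\frac1\tau+|b(t)|.$$
Also $[\partial_x\rho^{\inn}(t)]_\alpha$ is bounded by a constant times a power of $P$. Thus \eqref{loginequality} gives $|q^{\inn}(t)|\lesssim A(1/\tau+|b(t)|)$, and so
$$\int_I|q^{\inn}|\,dt\lesssim A(1+\tau B)\lesssim A.$$

\smallskip
\emph{Particles that do not cross.} By Proposition \ref{potential} and the preservation of area,
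\begin{equation}\label{outer}
q^{\out}(t)=\lim_{r\to0}\int_{\R^2}f_0^{\out}(c)\,(K^r)'(\xi_c(t))\,dc,
\end{equation}
uniformly on $I$. Consider the part of this integral where $\sigma_-\sigma_+\ge0$. Let $t$ be an interior point of $I$, and let $d=d(t)$ be its distance to $\{t_-,t_+\}$. We use $\xi=\xi_c(t)$ and $v=W_c(t)$ as the variables of integration.

Since $|\sigma|\ge\delta$ on the support of $f_0^{\out}$, Lemma \ref{coordinates}(a) gives $|\xi|\ge\delta d/(3\tau)$. It also gives $|\sigma_+|\le3\tau|\xi|/(t-t_-)$. For fixed $\xi$, the function $v\mapsto\sigma_+$ is monotone, with slope at least $(t_+-t)/2$ in absolute value, by \eqref{twist}. So the values of $v$ that occur form a set of measure $O(\min(V,|\xi|/d))$.

Hence this part of \eqref{outer} converges, locally uniformly in the interior of $I$, to a function $q^0$ with
$$|q^0(t)|\lesssim\int_{\delta d/(3\tau)}^\infty\min(V,\xi/d)\,\xi^{-1-\gamma}\,d\xi\lesssim\frac Ad.$$
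Indeed, the integral is $O(d^{-1}\log(2+V\tau/\delta))$ if $\gamma=1$, and $O(V^{1-\gamma}d^{-\gamma})$ if $\gamma<1$. The primitive of $q^0$ that vanishes at the midpoint of $I$ is thus $O(A\log(\tau/d))$, and its norm is $O(A)$.

\smallskip
\emph{Particles that cross.} On the set $\sigma_-\sigma_+<0$ we use the coordinates \eqref{crossingmap} and write $g(t_0,\nu)=f_0^{\out}(c)$. We put $g=0$ for $t_0\notin I$. Then $|g|\le\|f_0\|_\infty$. By Lemma \ref{coordinates}(b), $g$ vanishes for $|\nu|<\delta/2$. It also vanishes unless $|W(t_0)-\nu|\le V$. Thus $g(\cdot,\nu)\equiv0$ for $\nu$ outside a set $\Sigma\subset\{|\nu|\ge\delta/2\}$ of measure at most $2V+\tau\sup_t\|E(t)\|_\infty$. By Lemma \ref{field},
\begin{equation}\label{onelog}
\int_\Sigma|\nu|^{-\gamma}\,d\nu\lesssim A.
\end{equation}

Let $\phi$ be a smooth function with compact support in the interior of $I$, and let $s=t-t_0$. Since $K$ is odd and homogeneous,
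$$\lim_{r\to0}\int\phi(t)\,(K^r)'(\nu s)\,dt=-|\nu|^{-1-\gamma}\,\mathrm{p.v.}\!\int\phi'(t)K(s)\,dt.$$
The integrals on the left are bounded uniformly in $r$, $t_0$ and $\nu\in\Sigma$, as one sees by integrating by parts and using the oddness of $K^r$. Next, $\xi_c(t)$ and $\nu s$ have the same sign and comparable size. So by \eqref{kernel} and \eqref{cubic}, the difference $(K^r)'(\xi_c(t))-(K^r)'(\nu s)$ is also uniformly bounded. For $t\neq t_0$ it converges to $|\nu|^{-1-\gamma}\partial_tR(t;t_0,\nu)$.

We may therefore apply dominated convergence, with $dc=|\nu|\,dt_0\,d\nu$. In the sense of distributions on the interior of $I$, the crossing part of \eqref{outer} converges to the derivative of
$$b^1(t)=\int_\Sigma|\nu|^{-\gamma}\Big[\big(K*g(\cdot,\nu)\big)(t)+\int_Ig(t_0,\nu)R(t;t_0,\nu)\,dt_0\Big]\,d\nu.$$
For each $\nu$, the first term in the brackets has norm $\|\cdot\|_I\lesssim1$. When $\gamma=1$ this is the $L^2$ boundedness of the Hilbert transform, and when $\gamma<1$ it holds because $K$ is locally integrable. By Lemma \ref{wronskian}, the second term is $O(\tau B)=O(1)$. Minkowski's inequality and \eqref{onelog} now give $\|b^1\|_I\lesssim A$.

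Since $q=q^{\inn}+q^0+(b^1)'$ in the interior of $I$, adding the three primitives finishes the proof.
\end{proof}

We can now remove the hypothesis \eqref{hypothesis}. The result takes the place of the quasi-Lipschitz estimate in \cite{EP}.

\begin{theorem}\label{logestimate}
There is a constant $c_1>0$, independent of $T$, such that every interval $I\subset[0,T]$ with $|I|\le c_1/A$ satisfies
$$B(I)\le C_1A,\qquad\sup_{c}\,\sup_I|b_{c,I}|\lesssim AL.$$
\end{theorem}

\begin{proof}
We use the following observation. If two intervals $I'$ and $I''$ overlap in at least half of each, then $b_{c,I'}-b_{c,I''}$ is a constant, and averaging over the overlap gives
\begin{equation}\label{overlap}
|b_{c,I'}-b_{c,I''}|\le2B(I')+2B(I'').
\end{equation}
Apply this to the left, middle and right halves of an interval $I$. We find that $B(I)$ is at most an absolute constant $C_2\ge1$ times the largest value of $B$ on those three halves. Set $c_1=c_0/(C_1C_2)$.

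If $|I|\le1/P$, then $|b_{c,I}|\le|I|P\le1$, and both estimates hold. Suppose the first estimate is known for admissible intervals of length at most $2^k/P$, and let $I$ be admissible with $2^k/P<|I|\le2^{k+1}/P$. Then $B(I)\le C_2C_1A$, so \eqref{hypothesis} holds, and Proposition \ref{improvement} gives $B(I)\le C_1A$. This proves the first estimate by induction.

Given $t\in I$, choose nested intervals containing $t$, starting with $I$ and halving the length until it is at most $1/P$. This takes $O(L)$ steps. By \eqref{overlap}, each step changes the primitive by $O(A)$, which proves the second estimate.
\end{proof}

\begin{corollary}\label{growth}
For $0\le S\le t\le T$ we have $\|D\eta_{t,S}\|_\infty\lesssim AL^2e^{CA(t-S)}$.
\end{corollary}

\begin{proof}
Let $\tau=c_1/A$. Divide $[S,t]$ into $n\ge2$ equal parts of length at most $\tau/2$, with $n\lesssim1+A(t-S)$. Let $I_1,\dots,I_{n-1}$ be the unions of two consecutive parts. For a Jacobi field $z$ along $X_c$, put
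$$Z_k=|z|+\tau|z'-b_{c,I_k}z|.$$
By Lemma \ref{jacobi}(a), $Z_k$ varies by at most a constant factor on $I_k$. By \eqref{overlap}, $Z_k$ and $Z_{k+1}$ are comparable on $I_k\cap I_{k+1}$. Hence $Z_{n-1}(t)\le C^nZ_1(S)$. Finally, the pointwise bound in Theorem \ref{logestimate} gives $Z_1\lesssim L(|z|+|z'|)$ at time $S$, and $|z|+|z'|\lesssim AL\,Z_{n-1}$ at time $t$.
\end{proof}

\section{Local and global existence for the Vlasov equation}

Local existence is standard, because $E$ is at least as smooth as $\rho$; compare \cite{IVDB,CJ}. We include the argument in the form that we need.

\begin{theorem}\label{local}
Let $f_0\in C^{1,\alpha}(M\times\R)$ have compact support. Then \eqref{vlasov} has a solution on an interval $[0,T_0]$, where $T_0>0$ depends only on bounds for $\|f_0\|_{C^{1,\alpha}}$ and for the support of $f_0$. It is unique among compactly supported $C^1$ solutions. If $f_0$ is smooth, so is the solution.
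\end{theorem}

\begin{proof}
Put $f^{(0)}(t)=f_0$. Given $f^{(n)}$, let $E^{(n)}$ be its field, let $\eta^{(n)}$ be the flow of $(v,E^{(n)})$, and set $f^{(n+1)}(t)=f_0\circ(\eta^{(n)}_t)^{-1}$.

Suppose $f^{(n)}$ is supported within distance $1$ of $\supp f_0$, with $C^{1,\alpha}$ norm at most $C\|f_0\|_{C^{1,\alpha}}$ for a suitable absolute constant $C$. By \eqref{schauder}, $E^{(n)}$ is bounded in $C^{1,\alpha}$. For small $T_0$ the flow is then close to the identity in $C^{1,\alpha}$ on a neighborhood of the support, and $f^{(n+1)}$ obeys the same bounds.

Convolution with $K$ maps $L^2$ functions supported in a fixed compact subset of $M$ continuously into $L^2_{\mathrm{loc}}(M)$. Hence the identity
$$\big(\partial_t+v\partial_x+E^{(n)}\partial_v\big)\big(f^{(n+1)}-f^{(n)}\big)=-\big(E^{(n)}-E^{(n-1)}\big)\partial_vf^{(n)}$$
gives
$$\|f^{(n+1)}(t)-f^{(n)}(t)\|_{L^2}\le C\int_0^t\|f^{(n)}-f^{(n-1)}\|_{L^2}\,ds.$$
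The sequence therefore converges in $L^2$, uniformly in time, and by interpolation it converges in $C^1$ to a solution. The same $L^2$ estimate for the difference of two solutions proves uniqueness.

Now let $f_0$ be smooth and $k\ge2$, and suppose the iterates are bounded in $C^{k-1,\alpha}$ on $[0,T_0]$. When we differentiate the equation for the flow $k$ times, the derivatives of top order appear linearly. Using \eqref{schauder}, we obtain
$$\|f^{(n+1)}(t)\|_{C^{k,\alpha}}\le C_k+C_k\int_0^t\|f^{(n)}(s)\|_{C^{k,\alpha}}\,ds.$$
So the iterates are bounded in $C^{k,\alpha}$ on the same interval. By induction on $k$ the solution is smooth in $(x,v)$, and by the equation it is smooth in $t$.
\end{proof}

Thus a solution can cease to exist only if its $C^{1,\alpha}$ norm or its support becomes unbounded. The estimates of the last two sections rule this out.

\begin{theorem}\label{global}
Let $0<\gamma\le1$ and $\kappa\in\R$, and let $M$ be $\R$ or $\R/\Z$. Let $f_0$ be a real, compactly supported function on $M\times\R$ of class $C^{1,\alpha}$ for some $\alpha>0$. Then \eqref{vlasov} has a unique $C^1$ solution for all $t\in\R$ whose support is compact over each bounded time interval. It is smooth if $f_0$ is smooth. For a constant $C$ depending only on $\gamma$, $\kappa$ and $f_0$,
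$$\|\nabla f(t)\|_\infty+\sup_{\supp f(t)}|v|\le\begin{cases}\exp\big(Ce^{C|t|}\big)&\text{if }\gamma=1,\\[2pt] \exp\big(C(1+t^2)\big)&\text{if }\gamma<1.\end{cases}$$
\end{theorem}

\begin{proof}
We may assume $\alpha\le1/3$. Since $f(-t,x,-v)$ is also a solution, we need only consider $t\ge0$. Let $[0,T_*)$ be the maximal interval of existence, and let $0\le S\le T<T_*$.

Suppose first that $\gamma=1$, so that $A=L(T)$. By Lemma \ref{field} and Gronwall's inequality,
$$V(T)\le V(S)\,e^{CL(T)(T-S)}.$$
For $S\le t\le T$, Corollary \ref{growth} gives
$$\|D\eta_t\|_\infty\le C\,N(S)\,L(T)^3\,e^{CL(T)(T-S)}.$$
Taking logarithms, we find that for $T-S\le1$,
$$L(T)\le L(S)+3\log L(T)+CL(T)(T-S)+C.$$
If $T-S$ is smaller than a fixed constant, the two middle terms on the right add up to at most $\frac12L(T)+C$. Hence $L(T)\le2L(S)+C$. Iterating over intervals of that fixed length gives $L(T)\le Ce^{CT}$.

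Now suppose that $\gamma<1$. By Lemma \ref{field}, $V(t)\le V(0)+C\int_0^tV(s)^\gamma\,ds$, and so $A=V(T)^{1-\gamma}\lesssim1+T$. Corollary \ref{growth} with $S=0$ gives $L(T)\le2\log L(T)+C(1+T^2)$. Hence $L(T)\lesssim1+T^2$.

In either case, if $T_*$ were finite, $N(T)$ would stay bounded as $T\to T_*$. The support of $f$ would then stay bounded, and by Theorem \ref{polynomial} so would its $C^{1,\alpha}$ norm. Theorem \ref{local} would extend the solution beyond $T_*$, a contradiction. So $T_*=\infty$, and the stated estimates are the bounds on $L(T)$ just obtained.
\end{proof}

We return to the systems in the introduction.

\begin{corollary}\label{planar}
Let $d\ge1$ and $1\le\beta<2$. Let $F_0$ be a smooth, compactly supported function on $\T^d\times\R^d$ which is independent of $x_2,\dots,x_d$. Then \eqref{riesz}, with either sign, has a global smooth solution with datum $F_0$. In particular this holds for the flat Vlasov--Poisson system and the pure Vlasov--Manev system.
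\end{corollary}

\begin{proof}
Write $v=(v_1,v')$ and $\gamma=2-\beta$. On functions of $x_1$ alone, the operator $\partial_{x_1}(-\Delta)^{-\beta/2}$ has symbol $i\sgn(k)|k|^{\gamma-1}$. This is a nonzero real multiple of the Fourier transform of $\sgn(x)|x|^{-\gamma}$. Choose $\kappa$ accordingly, and solve \eqref{vlasov} on the circle with datum $f_0=\int F_0\,dv'$. If $\eta_t$ is the flow of this solution, set
$$F(t,x,v)=F_0\big(\eta_t^{-1}(x_1,v_1),v'\big).$$
Then $\int F\,dv'=f$, so the field of $F$ is $(E,0,\dots,0)$, and $F$ solves \eqref{riesz}.
\end{proof}

\begin{rem}
The proof relies on the fact that in one dimension each passing particle actually meets the trajectory $X$. In higher dimensions, integration in time leaves a singular integral in the impact parameter, and our argument says nothing about data without plane symmetry. In dimension one it also leaves open the supercritical range $\gamma>1$ of Example \ref{scaling}, and we do not know whether the doubly exponential rate is attained when $\gamma=1$.
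\end{rem}

\end{document}
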